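# Smallest Proofs Are NP-Hard to Approximate Within N^{1−ε}

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every ε > 0 it is NP-hard to tell whether a consequence of N Horn clauses follows from N^ε of them or needs (1−ε)N of them. This determines the approximability of smallest proofs and justifications in the description logic EL, and the lower bound holds for every sound calculus. We also obtain N^{1−ε}-hardness for Minimum Monotone Satisfying Assignment on circuits, for the number of lines in Frege and extended Frege proofs, for minimum keys, and for target set selection. To our knowledge, no polynomial factor was known to be NP-hard for any of these problems. These proofs do not use the PCP theorem. A separate argument gives NP-hardness within N^{c/log\* N} for monotone formulas.

## 1. Introduction

Alrabbaa, Baader, Borgwardt, Koopmann and Kovtunova [2] ask how hard it is to explain an entailment by a small proof. They show that deciding whether a proof of a given size exists is NP-complete, already for the ELK calculus for EL. The one case left open in their classification was settled in [3]. Finding a smallest *justification*, that is, a smallest set of axioms entailing the consequence, is also NP-hard [6].

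These results concern exact minima. For explanation, a reasonably small proof in any convenient calculus would do. We show that even this is out of reach unless P = NP.

### Previous results

The underlying problem is *Minimum Monotone Satisfying Assignment* (MMSA). Given a circuit C of AND and OR gates, one seeks opt(C), the least number of ones in an accepted input. Let N denote the instance size.

- Alekhnovich, Buss, Moran and Pitassi [1] introduced MMSA to study proof length. By their work and that of Dinur and Safra [14], MMSA and minimum proof length in Horn resolution, Frege and extended Frege are NP-hard to approximate within $2^{\log^{1-o(1)}N}$.
- The PCP of Dinur, Harsha and Kindler [13] improves the factor for MMSA to $N^{1/(\log\log N)^{O(1)}}$; see Hirahara [19]. Both MMSA bounds hold at depth three. We know of no better NP-hardness for unrestricted formulas or circuits. See [16] for a recent account of the problem.
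- Under a planted dense subgraph conjecture, Charikar, Naamad and Wirth [10] obtain $N^{1/3-\varepsilon}$ for circuit MMSA and $n^{1/2-\varepsilon}$ for target set selection on n vertices. For the latter, Chen [11] proved $2^{\log^{1-\varepsilon}n}$ assuming that NP is not in quasipolynomial time. Minimum keys are closely related to target sets [7].
- Umans [22] proved polynomial NP-hardness for a variant in which the circuit may use negations and is only promised to compute a monotone function. The reductions to proof length do not apply to that variant.
- For each fixed depth, MMSA has an $N^{1-\delta}$-approximation, with δ > 0 depending on the depth [12].

Stronger hardness of proof search is known for resolution on non-Horn formulas [5], and for Frege under cryptographic assumptions [8]. Polynomial-factor NP-hardness was recently proved for lattice and coding problems (see [18]), using linear constraints that are not available in monotone circuits.

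### New results

Throughout, ε ∈ (0, 1/2) is an arbitrary constant. All reductions are deterministic and run in polynomial time. A *Horn theory* is a set of clauses of the forms p, a → p and a ∧ b → p, where a, b, p are atoms.

**Theorem 1.** Given a Horn theory H with N clauses and an atom q with H ⊨ q, it is NP-hard to distinguish between the following cases.

- YES: some set of at most $N^\varepsilon$ clauses of H entails q.
- NO: every subset of H that entails q has at least (1−ε)N clauses.

**Theorem 2.** Given a monotone circuit C with v inputs and at most 2v gates of fan-in two, it is NP-hard to distinguish $\mathrm{opt}(C)\le v^\varepsilon$ from $\mathrm{opt}(C)\ge(1-\varepsilon)v$.

**Corollary 3.** Given an EL TBox with N axioms, each of constant size, and a subsumption that it entails, it is NP-hard to distinguish between the following cases.

- YES: the subsumption has an ELK proof with at most $N^\varepsilon$ vertices.
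- NO: every proof of it, in every sound calculus, uses at least (1−ε)N axioms.

**Theorem 4.** Fix a Frege or extended Frege system over ¬, ∧, ∨, →. For tautologies τ, it is NP-hard to approximate the least number of lines in a proof within $|\tau|^{1-\varepsilon}$, and the least number of symbols within $|\tau|^{1/2-\varepsilon}$.

**Theorem 5.** Minimum key on n attributes and target set selection on undirected n-vertex graphs are NP-hard to approximate within $n^{1-\varepsilon}$. This holds with O(n) dependencies or edges, and with all thresholds at most 2.

**Theorem 6.** For some c > 0, MMSA on monotone formulas of size N is NP-hard to approximate within $N^{c/\log^* N}$. The formulas have unbounded fan-in and depth O(log\* N).

The exponent in Theorems 1, 2 and 5 is optimal, because taking everything is a linear-factor approximation. Moreover, a single polynomial-time reduction with gap $N^{1-o(1)}$ would put NP in subexponential time, by exhaustive search over small solutions.

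### The idea

View a set of input bits as a filter on partial assignments to a 3-CNF. A disperser ensures that a tiny set lets all prefixes of one assignment through, while any set that is not almost full lets only polynomially many strings through. In the latter case, breadth-first search can list all the strings that pass. The main observation is that a monotone circuit can run this search. It stores the frontier in a hash table, where collisions cause only false acceptance, and takes the AND over a family of hash functions.

The AND over a perfect hash family comes from Marx [21], who hashes the input positions. We hash the nodes of an exponentially large search tree. The use of dispersers to create a gap follows Umans [22], and self-composition of circuits appears in [1].

In all reductions the source instance is assumed to be sufficiently large.

## 2. Monotone circuits can search

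In Sections 2–4, gates have fan-in two. Larger conjunctions and disjunctions abbreviate binary trees.

For 1 ≤ i ≤ n, let $P_i(u,x)$ be a circuit with $u\in\{0,1\}^i$ and $x\in\{0,1\}^M$. Assume it is built by AND and OR from constants, the variables $x_z$, and the literals $u_j$ and $\neg u_j$. A string u of length i *survives* x if $P_j(u_1\dots u_j,x)=1$ for all j ≤ i. The empty string always survives.

**Lemma 7.** Given $P_1,\dots,P_n$ and K ≥ 1, one can construct, in time polynomial in K and the total size of the $P_i$, a monotone circuit C(x) with constants such that:

(a) If some string of length n survives x, then C(x) = 1.

(b) If no string of length n survives x, and at most K strings of each length survive x, then C(x) = 0.

*Proof.* Fix a prime p. Let h(u) be the integer with binary expansion u, reduced modulo p. Thus h(uc) = 2h(u) + c for a bit c.

For 0 ≤ i ≤ n, $a\in\mathbb Z_p$, 1 ≤ j ≤ i and β ∈ {0,1}, we build wires with the following *intended values*:

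- live(i,a): some survivor u of length i has h(u) = a.
- bit(i,a,j,β): some survivor u of length i has h(u) = a and $u_j=\beta$.

Let live(0,a) be the constant [a = 0]. For i ≥ 1 and a bit c, put

$$\mathrm{ext}(i,a,c,j,\beta)=\begin{cases}\mathrm{bit}(i-1,a,j,\beta)&j<i,\\ [\beta=c]&j=i.\end{cases}$$

Let ok(i,a,c) be the AND of live(i−1,a) and a copy of $P_i$ in which $u_j$ is replaced by ext(i,a,c,j,1) and $\neg u_j$ by ext(i,a,c,j,0). Define

$$\mathrm{live}(i,a')=\bigvee_{2a+c\equiv a'}\mathrm{ok}(i,a,c),$$

$$\mathrm{bit}(i,a',j,\beta)=\bigvee_{2a+c\equiv a'}\mathrm{ok}(i,a,c)\wedge\mathrm{ext}(i,a,c,j,\beta).$$

Put $C_p=\bigvee_a\mathrm{live}(n,a)$. Let C be the AND of $C_p$ over the first $n^2K^2+1$ primes. This circuit is monotone and has polynomial size.

First, every live or bit wire is at least its intended value. We use induction on i. Suppose uc survives, and let a = h(u). Then live(i−1,a) = 1, and every literal that is true of uc has been replaced by a true wire. By monotonicity ok(i,a,c) = 1, which switches on the required wires at level i. This proves (a).

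Second, suppose h is injective on the survivors of each length. Then every such wire equals its intended value, again by induction on i. If live(i−1,a) = 1, there is exactly one survivor u of length i−1 with hash a, and the wires ext(i,a,c,·,·) are exactly the literals of uc. So ok(i,a,c) = 1 if and only if this u exists and uc survives. The claim at level i follows.

Now assume the hypothesis of (b). Multiply the absolute differences of all pairs of distinct survivors of equal length, read as integers. There are at most $nK^2$ factors, each a positive integer below $2^n$. The product therefore has at most $n^2K^2$ prime divisors. For one of our primes, h is injective on the survivors of each length, and then $C_p(x)=0$. ∎

We use the extractors of Guruswami, Umans and Vadhan [17, Theorem 1.5]. For all k ≤ n and δ > 0, they give an explicit map from n input bits and O(log n + log(1/δ)) seed bits to at least k/2 output bits. If the input has min-entropy at least k and the seed is uniform, the output is δ-close to uniform. Taking δ = 1/n and k = 2 log M gives the following.

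**Fact 8.** There is an absolute constant $c_0$ with this property. For n ≥ 2 and every power of two M with $4\le M^2\le2^n$, there is a polynomial-time computable map $E:\{0,1\}^n\times[D]\to[M]$ with $D\le n^{c_0}$ such that

$$|U|\ge M^2\quad\Longrightarrow\quad|E(U\times[D])|\ge(1-1/n)M.$$

**Proposition 9.** For every η ∈ (0,1) there are a constant c and a polynomial-time reduction as follows. It maps a 3-CNF φ on n variables to a constant-free monotone circuit C with M ≥ n inputs and $s\le M^c$ nodes, counting inputs and gates.

- If φ is satisfiable, then $\mathrm{opt}(C)\le M^\eta$.
- If φ is unsatisfiable, then $\mathrm{opt}(C)\ge(1-1/n)M$.

*Proof.* Let M be the least power of two that is at least $n^{(c_0+1)/\eta}$. For u of length i, put $\Gamma(u)=\{E(u0^{n-i},y):y\in[D]\}$. Define

$$P_i(u,x)=\bigwedge_{y\in[D]}\ \bigvee_{z\in[M]}\big([E(u0^{n-i},y)=z]\wedge x_z\big),$$

and add the conjunct φ(u) to $P_n$. The displayed formula says that x equals 1 on all of Γ(u). The bracketed tests have polynomial-size circuits that depend only on u, so their negations can be pushed down to the $u_j$.

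Apply Lemma 7 with $K=M^2$ to obtain C′, and let $C=C'\vee\bigwedge_z x_z$. Then C accepts the all-one input and, by (b), rejects the all-zero input. So its constants can be eliminated. We may also assume that its output is a gate.

If w satisfies φ, set $x_z=1$ exactly when z ∈ Γ(u) for some nonempty prefix u of w. Then w survives, and x has weight at most $nD\le M^\eta$.

Suppose φ is unsatisfiable and x has weight below (1−1/n)M. No string of length n survives. By Fact 8, fewer than $M^2$ strings of each length survive. Hence C(x) = 0. ∎

## 3. Proofs of Theorems 1 and 2 and Corollary 3

The circuit of Proposition 9 has far more gates than inputs. Self-composition makes this overhead negligible.

Take η = ε/2 and t = ⌈2(c+1)/ε⌉. Let $C^1=C$. Let $C^{j+1}$ be C applied to M copies of $C^j$ on disjoint inputs. Then $C^t$ has $M^t$ inputs and at most $2sM^{t-1}$ gates. Writing k = opt(C), we have $\mathrm{opt}(C^t)=k^t$. In the satisfiable case,

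$$(t+1)\,s\,k^t\le M^{c+1}M^{\varepsilon t/2}\le M^{\varepsilon t}.\tag{1}$$

**Proof of Theorem 2.** Replace each input of $C^t$ by the AND of s new inputs. The result has $v=sM^t$ inputs, at most 2v gates, and optimum $sk^t$. If φ is satisfiable, this is at most $v^\varepsilon$ by (1). Otherwise it is at least $(1-1/n)^tv\ge(1-\varepsilon)v$. ∎

**Proof of Theorem 1.** Take an atom for each node of $C^t$, and let q be the output. The theory H contains:

- the clause a ∧ b → p for each gate p = a ∧ b;
- the clauses a → p and b → p for each gate p = a ∨ b;
- for each input z, a chain of s clauses $z_1,\ z_1\to z_2,\ \dots,\ z_{s-1}\to z_s$, where $z_s=z$ and the other atoms are new.

Then H ⊨ q and $sM^t\le N\le sM^t(1+4/M)$.

Suppose φ is satisfiable. To derive q we need the top copy of C, then k copies below it, then $k^2$ copies below those, and so on. We use at most one clause per gate in these copies, together with $k^t$ chains. The total is at most $(t+1)sk^t\le N^\varepsilon$ clauses.

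Suppose φ is unsatisfiable and J ⊆ H entails q. In each chain, make true exactly the atoms derived before the first clause missing from J. Evaluate the gates in the usual way. This is a model of J, so q is true in it. Hence the inputs whose chains lie entirely in J satisfy $C^t$, and

$$|J|\ge s(1-1/n)^tM^t\ge(1-\varepsilon)N.\qquad∎$$

**Proof of Corollary 3.** Apply Theorem 1 with ε/2. Take a concept name $X_p$ for each atom p, and one further name A. Translate the three kinds of clause as

$$A\sqsubseteq X_p,\qquad X_a\sqsubseteq X_p,\qquad X_a\sqcap X_b\sqsubseteq X_p.$$

A set of clauses entails q if and only if its translation entails $A\sqsubseteq X_q$. One direction is forward chaining, and the other uses a one-element interpretation.

ELK simulates each forward-chaining step with at most three new vertices: the axiom, the conclusion $A\sqsubseteq X_p$, and possibly $A\sqsubseteq X_a\sqcap X_b$. This gives the YES case. In any sound proof, the axioms used entail the conclusion. This gives the NO case. ∎

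The NO case covers every deriver in the sense of [2], as well as the forgetting-based proofs introduced there.

## 4. Frege proofs, keys and target sets

### Proof of Theorem 4

A Frege system is a finite, sound and implicationally complete set of schematic rules. Extended Frege also allows lines (p → ψ) ∧ (ψ → p), where p does not occur in ψ, in earlier lines, or in the conclusion. A variable counts as one symbol.

Take H and q from Theorem 1, with a small constant δ in place of ε. For ℓ ≥ 1, let Φ be a balanced conjunction of the formulas $\neg^{2\ell}\gamma$ for γ ∈ H. Let τ be the tautology Φ → q. Then |τ| = Θ(ℓN).

*YES case.* Let J ⊆ H entail q, with $|J|\le N^\delta$. For each γ ∈ J, derive $\Phi\to\neg^{2\ell}\gamma$ in O(log N) lines. Derive $\neg^{2\ell}\gamma\to\gamma$ in O(ℓ) lines of length O(ℓ). Then carry out forward chaining under the hypothesis Φ, with O(1) lines per step. The proof has $O(N^\delta(\log N+\ell))$ lines and $O(N^\delta(\ell N\log N+\ell^2))$ symbols.

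*NO case.* We use the active-formula argument of [9, 1]. Let κ ≥ 2 bound the depth of the formulas in the rule schemas. Given a proof of τ, call a formula *exposed* if it occurs at depth less than κ in some line. Each line exposes fewer than $2^\kappa$ formulas, none longer than the line itself.

Let J be the set of γ ∈ H for which all of $\neg\gamma,\dots,\neg^{2\ell}\gamma$ are exposed. We claim that J ⊨ q.

Otherwise, take an assignment that satisfies J and falsifies q. Extend it to all formulas by the usual recursion, with one exception for each γ ∈ H∖J. For such a γ, choose an unexposed $\neg^j\gamma$ with 1 ≤ j ≤ 2ℓ, and declare it true if j is even and false if j is odd. The clauses contain no negation, so these exceptions do not interfere with each other. Give each extension variable, in order, the value of its defining formula.

This valuation respects the main connective of every exposed formula. So all extension lines are true and every rule application in the proof preserves truth. Hence every line is true. But Φ is true and q is false, a contradiction.

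Thus |J| ≥ N/2. There are at least ℓN exposed formulas, of total length $\Omega(\ell^2N)$. The proof therefore has Ω(ℓN) lines and $\Omega(\ell^2N)$ symbols.

Take ℓ = 1 for lines and ℓ = N for symbols. In both cases the gap is $\Omega(N^{1-\delta}/\log N)$, while |τ| is Θ(N) and $\Theta(N^2)$ respectively. ∎

### Proof of Theorem 5

A *key* for a set of functional dependencies is a set of attributes whose closure contains all attributes. In *target set selection*, a vertex becomes active once its number of active neighbours reaches its threshold. One seeks a smallest set of initially active vertices, called seeds, that eventually activates the whole graph.

We first consider directed networks of AND and OR nodes of fan-in two, with cycles allowed. Any node may be seeded, and the aim is to activate all nodes. This is a special case of minimum key: an AND node gives the dependency ab → p, and an OR node gives a → p and b → p.

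Take C from Proposition 9 and a constant t ≥ 2. For each $w\in[M]^t$, build gadgets with outputs $o_0(w),\dots,o_t(w)$ as follows.

- For j ≥ 1, the node $o_j(w)$ is the output of a private copy of C. Its z-th input is $o_{j-1}(w')$, where w′ is w with coordinate j set to z.
- The node $o_0(w)$ is the AND of $o_t(w')$ over all w′ that differ from w in at most one coordinate.

The network has at most $2tM^{t+c}$ nodes.

*YES case.* Let Z ⊆ [M] satisfy C, with $|Z|\le M^\eta$. Seed $o_0(w)$ for all $w\in Z^t$. By induction, $o_j(w)$ becomes active for all $w\in[M]^j\times Z^{t-j}$. So all $o_t(w)$ become active, then all $o_0(w)$, and then all nodes. This uses at most $M^{\eta t}$ seeds.

*NO case.* Suppose σ seeds activate everything. Activate the nodes one at a time, including the seeds. Let $A_j$ be the current set of w with $o_j(w)$ active. Stop when $|A_t|$ equals the integer $a=M^t/2^{t^2-1}$.

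Let I be the set of w such that all t axis-parallel lines through w lie in $A_t$. Let $\sigma_j$ count the seeds in the gadgets of layer j. Then $|A_0|\le|I|+\sigma_0$. A copy of C containing no seed needs at least M/2 active inputs to fire. Counting lines in direction j gives $|A_j|\le2|A_{j-1}|+\sigma_j$. Therefore

$$a\le2^t(|I|+\sigma).$$

The projection of I along any one coordinate has at most a/M points. The Loomis–Whitney inequality bounds $|I|^{t-1}$ by the product of the sizes of these t projections. So

$$|I|\le(a/M)^{t/(t-1)}=a\,(a/M^t)^{1/(t-1)}=a/2^{t+1}.$$

It follows that $\sigma\ge a/2^{t+1}=\Omega(M^t)$. Choosing η small and then t large proves the claim for keys.

For target sets, give AND nodes threshold 2 and OR nodes threshold 1. Replace each wire u → v by the one-way gadget of [11]. It has new vertices $a_1,a_2$ of threshold 1, a new vertex b of threshold 2, and edges $ua_1,ua_2,a_1b,a_2b,bv$.

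An active u activates the whole gadget, so any seed in the gadget can be moved to u. An unseeded gadget stays inactive until u is active. Hence the optimum is unchanged, and the size grows by a constant factor. ∎

## 5. Monotone formulas

Lemma 7 reuses gates heavily, so formulas need a different construction. We build a short fingerprint that determines each symbol of a long string after a few list-membership checks, and then apply the construction recursively to those checks. Low-degree extensions and recursive composition are standard PCP tools [4]. The notation in this section is independent of the previous ones.

For a power of two g, let $\Sigma=\Sigma_g$ be the field with $g^{32}$ elements. *Linear* means linear over $\mathbb F_2$.

### 5.1 The fingerprint

**Lemma 10.** Let L be sufficiently large, and let $g\ge L^{100}$ be a power of two. In time $g^{O(1)}$ one can construct:

- a set $\mathcal C$ of *cells*, with linear maps $\lambda_c:\Sigma^L\to\Sigma$;
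- a set Ω of *seeds*, with linear maps $h_\omega:\Sigma^L\to\Sigma^{O(1)}$;
- sets $Q(\omega,i)\subseteq\mathcal C$ of size $2^{O((\log\log L)^2)}$, for ω ∈ Ω and i ∈ [L].

They have the following property. Give each cell a list $\mathcal L_c\subseteq\Sigma$, with average list size at most g. Say that y *passes* Q if $\lambda_c(y)\in\mathcal L_c$ for all c ∈ Q. Then for at least half of the seeds ω there is a map $\mathrm{Dec}_\omega$ into $\Sigma^L$ such that, for all i and y,

$$y\text{ passes }Q(\omega,i)\quad\Longrightarrow\quad y_i=\mathrm{Dec}_\omega(h_\omega(y))_i.$$

*Proof.* **Encoding.** Put ℓ = ⌈log L⌉. Let $m=2^T$ be the least power of two that is at least 2ℓ/log ℓ. Let F be the field of size $q=2^{\lfloor(\log g)/(2m)\rfloor}$. Then

$$m\le\ell,\qquad q\ge\ell^6,\qquad g^{1/4}\le q^m\le g^{1/2}.$$

A symbol of Σ fits into 128m elements of F, and $128mL\le L^2\le\ell^m$. Fix H ⊆ F of size ℓ. Write y linearly into a table $H^m\to F$, using 128m points per symbol. Let $f_y:F^m\to F$ be its extension of degree less than ℓ in each variable. The total degree is less than $\ell^2$.

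**Samples.** We use a family $\mathcal S$ of $g^{O(1)}$ sequences, each of B = 800m+1 points of $F^m$, with this property:

(∗) If $X\subseteq F^m$ has density at most $q^{-1/2}$, then a random $s\in\mathcal S$ lies entirely in X with probability at most $g^{-50}$.

Take all walks with B vertices in an expander on $F^m$ of degree $q^{O(1)}$ whose nontrivial normalized eigenvalues have absolute value at most $q^{-1/2}$. A power of the Margulis–Gabber–Galil graph will do, since $q^m$ is a square. By the expander walk bound [20, Theorem 3.6], the probability is at most $(2q^{-1/2})^{B-1}\le q^{-200m}\le g^{-50}$.

For 1 ≤ j ≤ T, let $S_j(s)\subseteq F^{2^j}$ be the projection of the points of s to the first $2^j$ coordinates. Put $S_0(s)=H$. All these sets have size O(ℓ).

**Cells.** A *block of level j* is obtained from $F^m$ by letting one dyadic interval of $2^j$ coordinates vary and fixing the others. We identify it with $F^{2^j}$. A block V of level j ≥ 1 is a product V′ × V′, whose rows {u} × V′ and columns V′ × {w} are blocks of level j−1.

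For such a V, the *record* of y at (V,s) consists of the values of $f_y$ on $S_j(s)$ and on the grid $S_{j-1}(s)\times S_{j-1}(s)$, both taken inside V. Pad all records to a common length $d=O(\ell^2)$.

Fix a linear injection ι: F → Σ. For $\alpha\in F^k$ and r ∈ Σ, put $\mathrm{hash}_r(\alpha)=\sum_{e=1}^k\iota(\alpha_e)r^e$. The cells are the tuples (V,k,s,r) with 1 ≤ k ≤ d. The map of such a cell is $\mathrm{hash}_r$ of the first k entries of the record at (V,s). There are at most $2mq^md\le g$ pairs (V,k).

**Seeds and queries.** A seed is $\omega=(s_0,s_1,r_0,r_1)\in\mathcal S^2\times\Sigma^2$. Write $s_j=s_{j\bmod2}$ and $S_j=S_j(s_j)$. Thus two samples are reused alternately at all levels. Let $h_\omega(y)$ list the values of $f_y$ on $S_T$. This takes O(log g) bits.

On every affine line Λ, fix a set P(Λ) of $\ell^2$ points. For p ∈ V we define Q(V,p) recursively. At level 0 it is empty. At level j ≥ 1, for p = (p′,p″), first put

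$$R(V,p)=Q(V'\times\{p''\},p)\ \cup\bigcup_{u\in S_{j-1}}Q(\{u\}\times V',(u,p'')).$$

Then Q(V,p) consists of:

- the *own cells* of V, namely all (V,k,s,r) with $s\in\{s_0,s_1\}$ and $r\in\{r_0,r_1\}$;
- the cells in R(V,w), for all w ∈ P(Λ) and all lines Λ joining p to a point of $S_j\setminus\{p\}$.

Let Q(ω,i) be the union of $Q(F^m,p)$ over the points p that store $y_i$. Each level multiplies the size bound by $O(\ell^4)$, and T ≤ log ℓ. This gives the stated bound on |Q(ω,i)|.

Now fix the lists, and put $t=3g^{10}$.

**Step 1: few records can pass.** Call s *light* if the cells (·,·,s,·) have average list size at most $g^2$. All but a 1/g fraction of the s are light. For light s and any (V,k), the average list size over r is at most $g^3$.

For light s, call $\alpha\in F^k$ *popular* at (V,s) if $\mathrm{hash}_r(\alpha)\in\mathcal L_{(V,k,s,r)}$ for at least a $g^{-7}$ fraction of the r. There are fewer than t popular strings of each length. Indeed, two distinct strings have equal hashes for at most d values of r. So t popular strings would force the total size of these lists to be at least

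$$tg^{-7}|\Sigma|-t^2d/2>g^3|\Sigma|.$$

Let Pop(V,s) be the set of popular strings of length d. Take it to be empty if s is not light.

Call a nonempty string *critical* if it is unpopular, but deleting its last entry leaves a popular or empty string. For fixed light s there are at most $gqt\le3g^{12}$ critical strings, counted over all V. Each has its hashes at both $r_0$ and $r_1$ in the respective lists with probability less than $g^{-14}$. Every unpopular record has a critical prefix. Hence the following holds except with probability at most $2/g+6/g^2$ over ω:

(A) Whenever y passes the own cells of V, its record at (V,s) lies in Pop(V,s) for both $s=s_0$ and $s=s_1$.

**Step 2: decoders that do not depend on ω.** For every block V of level j, every $s\in\mathcal S$ and every $a:S_j(s)\to F$, we define a function $D_{V,s,a}:V\to F$. At level 0 it is the interpolating polynomial of degree less than ℓ.

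Let j ≥ 1. Each $s'\in\mathcal S$ and ρ ∈ Pop(V,s′) give a function φ: V → F as follows. Apply the row decoders with sample s′ to the grid part of ρ. This gives values on $S_{j-1}(s')\times V'$. Then apply the column decoders with sample s′. Let $\mathcal F(s')$ be the set of functions obtained in this way. It has at most t members.

For a line Λ ⊆ V, let $\varphi^\Lambda$ be the polynomial of degree less than $\ell^2$ on Λ that agrees with φ on P(Λ). Say that φ *supports* v at (s,a,p) if, for every $u\in S_j(s)\setminus\{p\}$, the line Λ through p and u satisfies

$$\varphi^\Lambda(p)=v\quad\text{and}\quad\varphi^\Lambda(u)=a(u).$$

For fixed (s,a,p), let Val(s′) be the set of values supported by members of $\mathcal F(s')$. Define $D_{V,s,a}(p)$ to be a value $v^*$ that lies in Val(s′) for the largest number of s′.

We show that other values are rarely supported. Fix V, p and two functions φ, φ′. Suppose that, for some a, they support different values at (s,a,p). Then $S_j(s)$ lies in the set X consisting of p and the zeros of the nonzero polynomials $\varphi^\Lambda-\varphi'^\Lambda$, over all lines Λ through p. The set X depends on neither s nor a. Its density is at most $1/q+\ell^2/(q-1)\le q^{-1/2}$. By (∗), such a conflict has probability at most $g^{-50}$ over s.

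Let χ(s) be the probability, over independent s′ and s″, that some member of $\mathcal F(s')$ conflicts in this way with some member of $\mathcal F(s'')$. Then $\mathbb E_s\,\chi(s)\le t^2g^{-50}$.

Fix s and a. Put $\pi=\Pr_{s'}[\mathrm{Val}(s')\not\subseteq\{v^*\}]$ and $\theta=\Pr_{s'}[v^*\in\mathrm{Val}(s')]$. For every $v\ne v^*$, the choice of $v^*$ gives

$$\Pr_{s''}[\mathrm{Val}(s'')\not\subseteq\{v\}]\ge\max(\theta,\pi-\theta)\ge\pi/2.$$

Hence $\chi(s)\ge\pi^2/2$.

At most t functions a occur as the first part of a record in Pop(V,s). The probability over (s,s′) that one of them has $\mathrm{Val}(s')\not\subseteq\{v^*\}$ is therefore at most

$$t\,\mathbb E_s\sqrt{2\chi(s)}\le\sqrt2\,t^2g^{-25}<13g^{-5}.$$

There are at most $g^2$ pairs (V,p), and $(s_j,s_{j-1})$ is uniform in $\mathcal S^2$ for each j. So the following holds except with probability at most $13/g^3$:

(B) For every V of level j ≥ 1, every p ∈ V and every a occurring in $\mathrm{Pop}(V,s_j)$, members of $\mathcal F(s_{j-1})$ support no value other than $D_{V,s_j,a}(p)$ at $(s_j,a,p)$.

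**Step 3: correctness.** At least half of the seeds satisfy (A) and (B). Fix such a seed. We show by induction on the level j that if y passes Q(V,p), then $f_y(p)=D_{V,s_j,a}(p)$, where a is the restriction of $f_y$ to $S_j$ inside V.

At level 0 this is interpolation. Let j ≥ 1. By (A), the record of y at $(V,s_{j-1})$ gives a function $\varphi\in\mathcal F(s_{j-1})$. Whenever y passes R(V,w), the induction hypothesis for the rows and then for the column gives $\varphi(w)=f_y(w)$. So $\varphi^\Lambda=f_y|_\Lambda$ on every line used in Q(V,p). Thus φ supports $f_y(p)$ at $(s_j,a,p)$. By (A), a occurs in $\mathrm{Pop}(V,s_j)$, and (B) completes the induction.

Finally, let $\mathrm{Dec}_\omega(a)$ read the L symbols from the function $D_{F^m,s_T,a}$. ∎

### 5.2 Recursion

A *system of size L* has L variables over Σ and at most L constraints. A constraint has a scope, and assigns a *guard* G(v) to each tuple v of values on that scope. A guard is a Boolean constant or an external Boolean variable. Given values for the external variables, the system is *solvable* if some $y\in\Sigma^L$ makes the guard of every constraint true.

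Encode the lists of Lemma 10 by Boolean variables $x_{c,\sigma}$, meaning $\sigma\in\mathcal L_c$. Consider the statement

> O(ω,a,i,v): some y passes Q(ω,i) and has $h_\omega(y)=a$ and $y_i=v$.

This statement is the solvability of a much smaller system. Let k = |Q(ω,i)|. As y ranges over the strings with $h_\omega(y)=a$ and $y_i=v$, the tuples $z=(\lambda_c(y))_{c\in Q(\omega,i)}$ form an affine subspace of $\Sigma^k$ over $\mathbb F_2$, or the empty set. This set is defined by k equations of the form $\sum_cM_c(z_c)=\text{constant}$, with linear maps $M_c:\Sigma\to\Sigma$. Introduce variables for the partial sums, and add the guards $x_{c,z_c}$.

The resulting system has scopes of size at most three. Pad it to a size $L'=2^{O((\log\log L)^2)}$ that depends only on L. Fix a constant $L^*\ge9$ such that, for $L\ge L^*$, Lemma 10 applies and $L'\le\sqrt L$. For large L, two steps of $L\mapsto L'$ bring L below log L. So O(log\* L) steps bring it below $L^*$.

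For a system $\mathfrak S$ of size L, with $g\ge L^{100}$, we define a monotone formula $\Phi(\mathfrak S)$ and a linear cost on its internal variables.

If $L<L^*$, take the OR over all $y\in\Sigma^L$ of the AND of the guards. The cost is 0. Otherwise, introduce new variables $x_{c,\sigma}$ and put

$$\Phi(\mathfrak S)=\bigwedge_\omega\ \bigvee_a\ \bigwedge_{\text{constraints}}\ \bigvee_v\Big(G(v)\wedge\bigwedge_{i\in\text{scope}}\Phi\big(O(\omega,a,i,v_i)\big)\Big).\tag{2}$$

Each tuple $(\omega,a,i,v_i)$ has its own internal variables, shared by all occurrences of its subformula. The cost is

$$\mathrm{cost}(\mathfrak S)=\frac1{|\mathcal C|}\sum_{c,\sigma}x_{c,\sigma}+\mathbb E_{\omega,i}\sum_{a}\sum_{v\in\Sigma}\mathrm{cost}\big(O(\omega,a,i,v)\big).$$

**Lemma 11.** Fix values for the external variables.

(a) If $\mathfrak S$ is solvable, then $\Phi(\mathfrak S)$ can be satisfied at cost at most the depth of the recursion.

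(b) If $\Phi(\mathfrak S)$ can be satisfied at cost at most $g/L^3$, then $\mathfrak S$ is solvable.

*Proof.* Both parts are clear for $L<L^*$. We continue by induction.

(a) Take a solution y and the lists $\{\lambda_c(y)\}$. For each (ω,i), satisfy the subformula with $a=h_\omega(y)$ and $v=y_i$ by induction. Set all other internal variables to 0. This level adds 1 to the cost.

(b) The average list size is at most g. By Markov's inequality, at least two thirds of the seeds satisfy

$$\mathbb E_i\sum_{a,v}\mathrm{cost}(O(\omega,a,i,v))\le3g/L^3.$$

Choose such a seed ω that also has a decoder. Each of its subformulas has cost at most $3g/L^2\le g/L'^3$. Choose an a that makes the OR in (2) true.

For each constraint there is then a tuple v with a true guard such that, by induction, $O(\omega,a,i,v_i)$ holds for every i in the scope. Lemma 10 gives $v_i=\mathrm{Dec}_\omega(a)_i$. So $\mathrm{Dec}_\omega(a)$ solves $\mathfrak S$. ∎

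### 5.3 Proof of Theorem 6

We reduce from gap 3SAT-5 [15]. Here every clause has three variables and every variable occurs in five clauses. For some δ > 0, it is NP-hard to distinguish satisfiable instances from those in which at most a 1−δ fraction of the clauses can be satisfied.

Let n be the number of variables. Let $g_0$ be the least power of two that is at least $n^{100}$, and put $g=2^{\lceil\log n/\log^*n\rceil}$.

At the top level, use (2) and its cost with parameters $(n,g_0)$. The constraints are the clauses. A guard is true exactly when v is a Boolean tuple satisfying the clause.

Express each top-level statement O(ω,a,i,v) as a system over the smaller alphabet $\Sigma_g$, by splitting each $z_c$ into O(log\* n) symbols. The linear equations are handled as before. The guards $x_{c,z_c}$ now have scopes of size O(log\* n). These systems have a common size $L_1=2^{O((\log\log n)^2)}$, so $g\ge L_1^{100}$. Continue the recursion with parameter g.

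There are r = O(log\* n) levels. The first two each multiply the formula size by $n^{O(1)}$, and each later level multiplies it by $g^{O(1)}$. So the formula has depth O(log\* n) and is constructed in polynomial time.

If the instance is satisfiable, the argument of Lemma 11(a) gives a satisfying assignment of cost at most r.

Conversely, suppose the formula has a satisfying assignment of cost at most $\sqrt g$. As in Lemma 11(b), choose a top-level seed ω that has a decoder and satisfies

$$\mathbb E_i\sum_{a,v}\mathrm{cost}(O(\omega,a,i,v))\le3\sqrt g.$$

Choose an a that makes the OR true. For all but a δ/6 fraction of the variables i, every subformula for (ω,i) has cost at most $18\sqrt g/\delta\le g/L_1^3$. By Lemmas 11(b) and 10, the string $\mathrm{Dec}_\omega(a)$ satisfies every clause that avoids the exceptional variables. These clauses form at least a 1−δ/2 fraction of all clauses. So the instance is not a NO instance.

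It remains to remove the weights. Let W be the product of $|\mathcal C|\,|\Omega|\,L$ over all levels. Then $W=n^{O(1)}$, and W is a common denominator for the coefficients of the cost. Replace each variable with coefficient w by the AND of Ww new variables, and eliminate constants. After padding, the size N satisfies $n\le N\le n^{O(1)}$. The gap is at least $\sqrt g/r\ge N^{c/\log^*N}$ for some constant c > 0. ∎

## 6. What remains open

For circuits, Horn and EL proofs, keys and target sets, the exponent 1−ε is optimal. For formulas, Theorem 6 falls short of a polynomial factor by log\* N in the exponent. Our methods give no new bound for constant-depth MMSA or for Label Cover.
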